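# Quantization of classical dynamical r-matrices and of Lie bialgebroids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every classical dynamical r-matrix is the classical limit of a solution of the Gervais–Neveu–Felder equation, as conjectured by Etingof. We also prove that every Lie bialgebroid is the classical limit of a quantum groupoid, as conjectured by Xu. Both theorems come from one monoidal functor, which takes Maurer–Cartan matrices of vector fields to bimodules over a star product.

## 1. Results

Throughout, $k$ is a field of characteristic zero. Tensor products of $k[[\hbar]]$-modules are completed.

### 1.1. The Gervais–Neveu–Felder equation

Let $\mathcal O$ be a commutative $k$-algebra with commuting derivations $\partial_1,\dots,\partial_n$ and elements $\lambda_1,\dots,\lambda_n$ such that $\partial_i\lambda_j=\delta_{ij}$. The main example is the field of meromorphic functions on $\mathfrak h^*=\mathbb C^n$. Let $\mathcal A$ be a unital associative algebra with commuting elements $h_1,\dots,h_n$.

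An element of $\mathcal O\otimes\mathcal A\otimes\mathcal A$ has *weight zero* if it commutes with every $h_i\otimes1+1\otimes h_i$. A *classical dynamical r-matrix* is a weight zero solution of
$$\sum_i\big(h_i^{(1)}\partial_ir^{23}-h_i^{(2)}\partial_ir^{13}+h_i^{(3)}\partial_ir^{12}\big)+[r^{12},r^{13}]+[r^{12},r^{23}]+[r^{13},r^{23}]=0.\tag{1}$$

**Theorem A.** *Let $r$ be a classical dynamical r-matrix. Assume one of the following:*

1. *$\mathcal O$ is a field.*
2. *$\mathcal A=U(\mathfrak g)$ for a Lie algebra $\mathfrak g$, $h_i\in\mathfrak g$, $r\in\mathcal O\otimes\mathfrak g\otimes\mathfrak g$, and $r+r^{21}\in(S^2\mathfrak g)^{\mathfrak g}$.*

*Then there is a weight zero element $R=1-\hbar r+O(\hbar^2)$ of $(\mathcal O\otimes\mathcal A\otimes\mathcal A)[[\hbar]]$ such that*
$$R^{12}(\lambda-\hbar h^{(3)})\,R^{13}(\lambda)\,R^{23}(\lambda-\hbar h^{(1)})=R^{23}(\lambda)\,R^{13}(\lambda-\hbar h^{(2)})\,R^{12}(\lambda).\tag{2}$$

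The shifts in (2) are defined by Taylor's formula. For meromorphic functions and $\mathcal A=\operatorname{End}V$, case 1 is Etingof's conjecture that any classical dynamical r-matrix can be quantized [E, §2.6]. It imposes no condition on $r+r^{21}$. For $\mathcal A=U(\mathfrak g)$ it gives universal solutions of (2) for an arbitrary Lie algebra $\mathfrak g$.

**Previous results.** Arnaudon, Avan, Frappat and Ragoucy [AAFR], following [ABRR, JKOS], constructed universal solutions attached to simple Lie algebras and superalgebras. Quantizations were also known for:

- constant r-matrices [EK];
- skew-symmetric dynamical r-matrices, under splitting, reductivity or nondegeneracy hypotheses [X3, C2, AC];
- the r-matrices of generalized Belavin–Drinfeld triples [ESS], and the Alekseev–Meinrenken r-matrices [EE1];
- modified dynamical r-matrices in the reductive case, when the modifying trivector comes from a constant r-matrix [H].

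### 1.2. Lie bialgebroids

A *Lie bialgebroid* over a smooth manifold $M$ is a dual pair of Lie algebroids $(A,A^*)$ such that $d_A$ is a derivation of the Schouten bracket on $\Gamma(\Lambda A^*)$ [MX, KS]. Let $d_*$ be the differential on $\Gamma(\Lambda A)$ defined by $A^*$, and let $U$ be the enveloping algebra of $A$.

A *quantum groupoid* [X1, X2] is a bialgebroid $(U[[\hbar]],C^\infty(M)[[\hbar]],\alpha,\beta,\Delta,\varepsilon)$ that reduces to $U$ modulo $\hbar$ and has the same unit elements. No antipode is required. Its classical limit is defined, for $f\in C^\infty(M)$ and $X\in\Gamma(A)$, by
$$\delta f=\frac{\alpha(f)-\beta(f)}{\hbar}\bmod\hbar,\qquad \delta X=\Delta^1X-(\Delta^1X)^{21},$$
where $\Delta^1X=\hbar^{-1}(\Delta X-X\otimes1-1\otimes X)\bmod\hbar$. It *quantizes* $(A,A^*)$ if $\delta=d_*$.

**Theorem B.** *Every Lie bialgebroid admits a quantization.*

Xu conjectured this in 1997 [X1]. It was known for Lie bialgebras [EK], for Poisson manifolds [K], and for triangular Lie bialgebroids [X2, C1]. Pulmann and Ševera [PS] quantized a special class of Poisson Hopf algebroids. Morand [M] found a potential obstruction to quantizing all Lie bialgebroids by universal graph formulas. Our construction depends on choices and does not assert that such formulas exist.

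### 1.3. Method

Both classical objects give a dg Gerstenhaber algebra with a morphism to polyvector fields. We quantize this algebra to a dg bialgebra, whose Maurer–Cartan matrices form an ordinary monoidal category. A formality theorem then gives a monoidal functor to bimodules. For Theorem A we construct a braided object in the category and identify its bimodule exactly. For Theorem B we show that the functor is representable and compute the classical limit of its endomorphism algebra.

The passage between Gerstenhaber algebras and dg bialgebras is Tamarkin's idea [T1, T2]. Section 3 adapts the formality argument of Dolgushev, Tamarkin and Tsygan [DTT]. The viewpoint comes from shifted Poisson geometry [CPTVV, S], where Pridham [P] has quantized 1-shifted coisotropic structures at the homotopical level. For monoidal derived categories of $B_\infty$-algebras, see [LWZ].

## 2. Gerstenhaber algebras and dg bialgebras

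We use cohomological grading and Koszul signs. Write $sY=Y[1]$. The tensor coalgebra $T^c(sY)$ is spanned by words $y_1|\cdots|y_m$ and has the deconcatenation coproduct $\Delta$. Let $\mathrm{pr}$ be the projection onto letters. A coalgebra map from a conilpotent coalgebra to $T^c(sY)$, or a coderivation along such a map, is determined by its composite with $\mathrm{pr}$.

A *$B_\infty$-algebra* is a dg bialgebra $K=(T^c(sY),*,\Delta,d)$ whose unit is the empty word. Let $b_m$ be $\mathrm{pr}\circ d$ on words of length $m$. The letters form a dg Lie algebra under $b_1$ and the commutator. The formula $b_2(x|y)=(-1)^{|x|}xy$, with $|x|$ the degree in $Y$, defines an associative product on $H(Y)$. A morphism is a dg bialgebra map. We call it a *quasi-isomorphism* if it is one on letters.

### 2.1. Quantization and dequantization

We use the following form of the Etingof–Kazhdan theorem.

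**Theorem** ([EK], [PS]). *Universal formulas over $\mathbb Q$ deform a Poisson Hopf algebra, in any $\mathbb Q$-linear symmetric monoidal category, to a Hopf algebra with the same unit and counit. The coefficient of $\hbar^j$ in each structure map contains the bracket $j$ times, and the commutator is $\hbar\{\,,\}+O(\hbar^2)$.*

These formulas are invertible, by the following argument from [EE2]. Filter the prop of Hopf algebras with invertible antipode by powers of the ideal generated by the commutator. The prop of Poisson Hopf algebras surjects onto the associated graded prop, and quantization provides a left inverse to this surjection. So quantization is an isomorphism of completed props.

Now consider dg Hopf algebras with an exhaustive Hopf filtration $k=F_0\subset F_1\subset\cdots$ that is lowered by one by the Poisson bracket, respectively by the commutator. On these the formulas are locally finite at $\hbar=1$. We obtain inverse functors $Q$ and $Q^{-1}$. They preserve the filtered complex, the unit, the counit and the associated graded Hopf algebra.

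On $F_1\cap\ker\varepsilon$, the commutator of $Q(B)$ equals the bracket of $B$, since the difference lies in $F_0\cap\ker\varepsilon=0$. Every $B_\infty$-algebra lies in the domain of $Q^{-1}$, because its length filtration has the shuffle algebra as associated graded.

### 2.2. The bialgebra $K(E)$

Let $E$ be a dg Gerstenhaber algebra, possibly without unit. Its bar construction $\operatorname{Bar}E=T^c(sE)$ is a dg Poisson Hopf algebra [F]. It has the shuffle product, the differential with components $d_E$ and $x|y\mapsto(-1)^{|x|}xy$, and the bracket determined by
$$\mathrm{pr}\{a,b\}=[\mathrm{pr}\,a,\mathrm{pr}\,b].$$

The coalgebra map $Q(\operatorname{Bar}E)\to T^c(sE)$ induced by $\mathrm{pr}$ is the identity on the associated graded, so it is an isomorphism. Transport of structure gives a $B_\infty$-algebra $K(E)$, functorial in $E$.

**Lemma 1.**

(a) *The components of $*$ are universal Lie polynomials, and the commutator of letters is the bracket of $E$. We have $b_1=d_E$ and $b_2(x|y)=(-1)^{|x|}xy$. For $m\ge3$, $b_m$ is a universal expression with one product and $m-2$ brackets.*

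(b) *If $E$ is unital and $m\geq3$, then $b_m$ vanishes on words containing the letter $1$.*

(c) *The commutator in $K(E)$ with a letter $x$ is the letterwise action $\operatorname{ad}_x$.*

*Proof.* (a) The Poisson Hopf operations of $\operatorname{Bar}E$ use only permutations and brackets. The same is therefore true of the quantized operations and of the transport isomorphism. This isomorphism fixes letters and commutes with the letterwise action of $d_E$. The assertions follow, using §2.1 for the commutator.

(b) By the Leibniz rule, $b_m$ is a sum of products of two Lie monomials. For $m\ge3$ it therefore vanishes if two arguments equal $1$.

Evaluate $\mathrm{pr}\,d^2=0$ on a word of length $m+1$ with two adjacent letters $1$. The terms involving $b_1$ cancel. The composites of $b_i$ and $b_j$ with $3\le i,j<m$ vanish by induction. Exactly three terms remain, each equal to $\pm b_m(\cdots|1|\cdots)$. Thus an odd multiple of this element is zero.

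(c) This is an identity between Lie polynomials, so we may assume that $sE$ is a free Lie algebra in degree zero and that $E$ has zero product. Let $c_x$ be the commutator with $x$, and put $\theta_x=c_x-\operatorname{ad}_x$. This is a derivation and a coderivation. It kills letters, so it commutes with every $c_y$. Hence
$$\theta_{[y,x]}=[\operatorname{ad}_y,\theta_x]=-[\theta_y,\theta_x].$$
Suppose that $m\ge2$ is the least arity in which the Lie polynomial $\mathrm{pr}\,\theta_x(y_1|\cdots|y_m)$ is nonzero. The right side lowers length by at least $2m-2>m-1$. So this polynomial vanishes when $x$ is replaced by $[y,x]$. But $[y,x],y_1,\dots,y_m$ freely generate a free Lie subalgebra, a contradiction. ∎

## 3. Formality

In Sections 3 and 4, $(\mathcal O,\Theta)$ is one of two pairs: $C^\infty(M)$ with its vector fields, or the algebra of §1.1 with $\Theta=\bigoplus_i\mathcal O\partial_i$. Let $T=\Lambda_{\mathcal O}\Theta$, with the Schouten bracket and zero differential.

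Let $D$ be the complex of polydifferential Hochschild cochains, built from $\Theta$, that vanish when an argument is $1$. The Hochschild–Kostant–Rosenberg theorem says that $\mathcal O=H^0(D)$ and $\Theta=H^1(D)$ induce an algebra isomorphism $T\cong H(D)$. In both cases it follows by filtering by order, which gives the cobar complex of $\operatorname{Sym}_{\mathcal O}\Theta$.

Regard $sD$ as a subspace of $\operatorname{Hom}(T^c(s\mathcal O),s\mathcal O)$. The brace $x\{y_1,\dots,y_m\}$ is the sum of all order-preserving insertions of the $y_j$ into $x$. Braces make $K_D=T^c(sD)$ a $B_\infty$-algebra [GJ]. Its product satisfies
$$\mathrm{pr}\big(x*(y_1|\cdots|y_m)\big)=x\{y_1,\dots,y_m\},$$
and $\mathrm{pr}(a*b)=0$ when $a$ has length at least two. Its differential is the commutator with the multiplication $\mu$ of $\mathcal O$.

**Proposition 2.** *There are quasi-isomorphisms of $B_\infty$-algebras*
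$$K(T)\longleftarrow K_1\longrightarrow K_2\longleftarrow K_D$$
*that induce the identity on $H^0=\mathcal O$ and $H^1=\Theta$.*

*Proof.* **Step 1: dequantization.** Put $B=Q^{-1}(K_D)$. Since $B$ is commutative, the convolution logarithm $\log(\mathrm{id})$ kills $1$ and $(\ker\varepsilon)^2$. It also fixes primitives. Hence $\mathrm{pr}\circ\log(\mathrm{id})$ induces a Hopf algebra map from $B$ to the shuffle algebra $T^c(sD)$. This map is the identity on the associated graded, and we use it to identify the two.

Let $b'_m$ be the components of the resulting differential. On letters, the differential and bracket are those of $sD$. On cocycles, $b'_2$ differs from $b_2$ by a coboundary. Every component of the bracket is a universal expression in braces. Every $b'_m$ is such an expression with one occurrence of $\mu$.

**Step 2: a common part of $B$ and $\operatorname{Bar}T$.** Consider words with letters in $\mathcal O$ or $\Theta$, at most one of them in $\Theta$. They span a subcoalgebra of $\operatorname{Bar}T$ that is closed under the differential and bracket. We claim that the differential and bracket of $B$ agree with those of $\operatorname{Bar}T$ on these words.

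It suffices to compare components. These vanish on shuffle products, so we may put the vector field last in each word. As letters, functions have degree $-1$ and vector fields have degree $0$, and $sD$ has no degrees below $-1$. Also $D^0$ and $D^1$ contain no nonzero coboundaries. By Step 1, it remains to prove the vanishing of
$$p(a,b,X)=b'_3(a|b|X),\qquad q_X(a,Y)=\mathrm{pr}\{X,a|Y\},$$
where $a,b\in\mathcal O$ and $X,Y\in\Theta$. By universality,
$$p(a,b,X)=\kappa_1aX(b)+\kappa_2bX(a),\qquad q_X(a,Y)=\kappa_3XY(a)+\kappa_4YX(a),$$
with constants independent of $(\mathcal O,\Theta)$.

The identity $\mathrm{pr}\,d^2(a|b|c|X)=0$ reads
$$0=p(ab,c,X)-p(a,bc,X)+p(a,b,cX)-a\,p(b,c,X)=-\kappa_1abX(c)+\kappa_2bcX(a).$$
Testing on a polynomial ring gives $\kappa_1=\kappa_2=0$. The identity $\mathrm{pr}\,d\{X,a|b|Y\}=\mathrm{pr}\{X,d(a|b|Y)\}$ then reads
$$0=q_X(ab,Y)-q_X(a,bY)-a\,q_X(b,Y)=(\kappa_3+\kappa_4)X(a)Y(b)+\kappa_4Y(a)X(b).$$
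So $\kappa_3=\kappa_4=0$, which proves the claim.

The indecomposables $\ker\varepsilon/(\ker\varepsilon)^2$ of a dg Poisson Hopf algebra form a dg Lie bialgebra. Let $\mathfrak l$ be that of $B$. The words above span a dg Lie sub-bialgebra $\mathfrak m\subset\mathfrak l$. By the claim, $\mathfrak m$ is also a dg Lie sub-bialgebra of the indecomposables of $\operatorname{Bar}T$.

**Step 3: cobar constructions.** The cobar construction $\Omega\mathfrak l=\operatorname{Sym}^{\ge1}(s^{-1}\mathfrak l)$ is a dg Gerstenhaber algebra. Its differential comes from the differential and cobracket of $\mathfrak l$, and its bracket extends that of $\mathfrak l$. The maps $\mathrm{pr}:\mathfrak m\to sT$ and $\mathfrak m\subset\mathfrak l$ give morphisms $T\leftarrow\Omega\mathfrak m\to\Omega\mathfrak l$.

The projection $B\to\mathfrak l$ induces a dg Hopf map $B\to\operatorname{Bar}\Omega\mathfrak l$. It is Poisson because its composite with $\mathrm{pr}$ preserves brackets. On letters it is the map $D\to\Omega\mathfrak l$ from a $C_\infty$-algebra to its bar–cobar construction, which is a quasi-isomorphism [LV, §11.4].

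Next we show that $\Omega\mathfrak m\to T$ is a quasi-isomorphism. Write $\mathfrak m=\mathfrak m_0\oplus\mathfrak m_1$ according to the number of vector fields, so that $\mathfrak m_1\cong T^c(s\mathcal O)\otimes s\Theta$. By the same bar–cobar theorem, $\widetilde{\mathcal O}=k\oplus\Omega\mathfrak m_0$ resolves $\mathcal O^+=k\oplus\mathcal O$. Moreover
$$k\oplus\Omega\mathfrak m=\operatorname{Sym}_{\widetilde{\mathcal O}}(\widetilde{\mathcal O}\otimes s^{-1}\mathfrak m_1)$$
is a semifree $\widetilde{\mathcal O}$-module. Base change to $\mathcal O^+$ therefore preserves its cohomology. After base change it is the symmetric algebra of the bar resolution of the $\mathcal O^+$-module $\Theta[-1]$. This module is projective, since $\mathcal O^+\cong k\times\mathcal O$. The resolution is thus a homotopy equivalence, and so are its symmetric powers. The cohomology is $k\oplus T$, as required.

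Finally, the composite $T\cong H(\Omega\mathfrak m)\to H(\Omega\mathfrak l)\cong H(D)$ is multiplicative and is the identity on $\mathcal O$ and $\Theta$. It is therefore an isomorphism. Now apply $Q$ to
$$\operatorname{Bar}T\longleftarrow\operatorname{Bar}\Omega\mathfrak m\longrightarrow\operatorname{Bar}\Omega\mathfrak l\longleftarrow B.\qquad∎$$

## 4. A monoidal functor to bimodules

### 4.1. Maurer–Cartan matrices

Let $K=T^c(sY)[[\hbar]]$ carry a $k[[\hbar]]$-linear $B_\infty$-structure. Let $\bar H$ be the cohomology of $Y$ for the differential $b_1\bmod\hbar$. We assume that the algebra $\bar H$ is unital and that morphisms preserve its unit.

For vector spaces $V,W$ of any dimension, regard homogeneous elements of $\operatorname{Hom}(V,T^c(sY)\otimes W)[[\hbar]]$ as matrices with rows indexed by a basis of $V$. The maps $d$, $\Delta$ and $\mathrm{pr}$ act entrywise. We use three products:

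- $a|b$ is the matrix product in which entries are concatenated;
- $a\boxtimes b$ is the matrix product in which entries are tensored;
- $a*b$ is the Kronecker product in which entries are multiplied in $K$.

For $\xi\in\hbar\operatorname{Hom}(V,Y^1\otimes V)[[\hbar]]$, put $g=1+\xi+\xi|\xi+\cdots$. These are exactly the degree zero matrices with $g\equiv1\bmod\hbar$ and $\Delta g=g\boxtimes g$. Since $d$ is a coderivation,
$$dg=g|c|g,\qquad c=\mathrm{pr}\,dg.\tag{3}$$
An *object* is a pair $(V,\xi)$ with $dg=0$. We often denote it by $V$, and its matrices by $\xi_V$ and $g_V$.

For objects $V,W$, put $\operatorname{Hom}^\bullet(V,W)=\operatorname{Hom}(V,Y^\bullet\otimes W)[[\hbar]]$. For $a$ in this space, put $\hat a=g_V|a|g_W$. The matrices $\hat a$ are exactly the solutions of $\Delta\hat a=g_V\boxtimes\hat a+\hat a\boxtimes g_W$. For $b\in\operatorname{Hom}^\bullet(W,Z)$, define
$$\partial a=\mathrm{pr}\,d\hat a,\qquad b\circ a=\mathrm{pr}\,d(g_V|a|g_W|b|g_Z).$$
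These are the usual operations on twisted complexes. The identity $d^2=0$ shows that $\partial^2=0$, that composition satisfies the Leibniz rule, and that it is associative on $H^0$. Let $\mathcal C(K)$ have these objects, with morphisms $H^0\operatorname{Hom}^\bullet(V,W)$.

Modulo $\hbar$, cohomology classes are matrices over $\bar H$, and composition is matrix multiplication. Call a cocycle $(V,\xi)\to(V,\xi')$ *special* if its class modulo $\hbar$ is the identity matrix. A map of complete torsion-free complexes that is a quasi-isomorphism modulo $\hbar$ is a quasi-isomorphism, and remains one modulo $\hbar^2$. In particular, composition with a special cocycle, on either side, is a quasi-isomorphism.

A morphism $f:K\to K'$ acts on objects by $g\mapsto f(g)$ and on cochains by $a\mapsto\mathrm{pr}f(\hat a)$. Denote this operation by $f_*$.

**Lemma 3.** *Suppose that $f$ is a quasi-isomorphism modulo $\hbar$. For every object $(V,\xi')$ over $K'$ there are an object $(V,\xi)$ over $K$ and a special cocycle $e:f_*(V,\xi)\to(V,\xi')$.*

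*Proof.* Start with $\xi=0$ and with $e$ representing the identity matrix modulo $\hbar$. Suppose that $c=\mathrm{pr}\,dg$ and $z=\mathrm{pr}\,d(f(g)|e|g')$ are divisible by $\hbar^m$, where $m\ge1$. Apply $\mathrm{pr}\,d$ to (3) and to
$$d(f(g)|e|g')=f(g|c|g)|e|g'+f(g)|z|g'.$$
This gives
$$b_1c\equiv0,\qquad b_2(f(c)|e)+b_1z\equiv0\pmod{\hbar^{m+1}}.$$
Adding $\hbar^my$ to $\xi$ changes $c$ by $\hbar^mb_1y$ and $z$ by $\hbar^mb_2(f(y)|e)$, modulo $\hbar^{m+1}$.

The map $y\mapsto b_2(f(y)|e)$ induces an isomorphism on cohomology modulo $\hbar$. Hence the leading term of $c$ is exact, and a first choice of $y$ removes it. The leading term of $z$ is then closed. A second, closed $y$ makes it exact, and a change of $e$ by a multiple of $\hbar^m$ removes it. These corrections converge. ∎

Define tensor products by
$$g_{V\otimes W}=g_V*g_W,\qquad a\otimes W=\mathrm{pr}(\hat a*g_W),\qquad W\otimes a=\mathrm{pr}(g_W*\hat a),$$
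and put $\mathbf 1=(k,0)$.

**Lemma 4.** *$\mathcal C(K)$ is a strict monoidal category, and $f_*$ is a strict monoidal functor. It is an equivalence if $f$ is a quasi-isomorphism modulo $\hbar$.*

*Proof.* *Identities.* Lemma 3 with $f=\mathrm{id}$ gives a special $e:V'\to V$ for every object $V$. There is a unique class $1_V$ with $1_V\circ e=e$. It is special and idempotent. Composition with a special idempotent is both bijective and idempotent, so such a class is an identity morphism. Special morphisms are then invertible, by Yoneda's lemma.

*Composition.* Let $a:V\to W$ and $b:W\to Z$ be cocycles of degree zero. Any matrix $w$ with
$$\Delta w=g_V\boxtimes w+\hat a\boxtimes\hat b+w\boxtimes g_Z\tag{4}$$
differs from $g_V|a|g_W|b|g_Z$ by a matrix of the form $\hat c$. So $\mathrm{pr}\,dw$ represents $b\circ a$. This description is preserved by $f$, and by Kronecker multiplication with the matrix $g$ of any object. Thus $f_*$ and tensoring with an object preserve composition. They preserve special morphisms, and hence identities.

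*Interchange.* For cocycles $a:V\to V'$ and $b:W\to W'$ of degree zero, the matrix $x=\hat a*\hat b$ is closed. Since $\hat a$ and $\hat b$ are odd,
$$\Delta x=g_{V\otimes W}\boxtimes x+x\boxtimes g_{V'\otimes W'}+(\hat a*g_W)\boxtimes(g_{V'}*\hat b)-(g_V*\hat b)\boxtimes(\hat a*g_{W'}).$$
If $w$ satisfies (4) for $(a\otimes W')\circ(V\otimes b)$, then $w+x$ satisfies it for $(V'\otimes b)\circ(a\otimes W)$. These two composites are therefore equal.

Strict associativity, strict unitality and strictness of $f_*$ follow from the corresponding properties of $*$. If $f$ is a quasi-isomorphism modulo $\hbar$, then $f_*$ is a quasi-isomorphism on Hom complexes. It is essentially surjective by Lemma 3. ∎

To compute classical limits we also use $\mathcal C_2(K)$. It has the same objects, with morphisms $H^0(\operatorname{Hom}^\bullet/\hbar^2)$. Lemma 4 holds for it with the same proof. It contains two kinds of distinguished morphisms.

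- Every matrix $\psi$ over $\bar H^0$ defines a morphism $\hbar\psi$.
- Since $\xi_{V\otimes W}\equiv\xi_V\otimes1+1\otimes\xi_W\bmod\hbar^2$, the flip identifies $V\otimes W$ and $W\otimes V$ modulo $\hbar^2$. The identity morphism thus defines $\sigma:V\otimes W\to W\otimes V$.

### 4.2. The categories $\mathcal C(E)$

Let $E$ be a unital dg Gerstenhaber algebra in degrees $\ge0$. Write $\mathcal C(E)$ for the category attached to $K(E)[[\hbar]]$, **with $d_E$ replaced by $\hbar d_E$**. Its morphisms are closed matrices over $E^0[[\hbar]]$. Writing $\xi=\hbar\omega+O(\hbar^2)$, Lemma 1(a) gives
$$\begin{aligned}\mathrm{pr}\,dg&=\hbar^2(d_E\omega-\omega\omega)+O(\hbar^3),\\ \partial a&=\hbar\big(d_Ea-\omega_Va+(-1)^{|a|}a\,\omega_W\big)+O(\hbar^2).\end{aligned}\tag{5}$$

Call a matrix *constant* if its entries are scalar multiples of $1\in E^0$. By Lemma 1(b), a constant matrix satisfies $\partial a=a\xi_W-\xi_Va$, and composition with it is exactly matrix multiplication. In particular, $1_V$ and $\sigma$ are the constant identity and flip matrices.

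For a Poisson bivector $\pi\in T^2$, write $T_\pi=(T,[\pi,\cdot])$.

**Proposition 5.** *There are a star product $\mathcal O_\hbar=(\mathcal O[[\hbar]],\star)$ with unit $1$ and a $k[[\hbar]]$-linear monoidal functor*
$$F:\mathcal C(T_\pi)\to\mathcal O_\hbar\text{-bimodules},\qquad J:F(V)\otimes_{\mathcal O_\hbar}F(W)\xrightarrow{\ \sim\ }F(V\otimes W),$$
*with $F(\mathbf 1)=\mathcal O_\hbar$ and the following properties.*

(a) *$F(V)=(\mathcal O\otimes V)[[\hbar]]$ is the topologically free left module on $V$. In a basis, its right action is $v_a\cdot f=\sum_b\varphi_{ab}(f)v_b$, where $\varphi$ is a matrix of formal differential operators and $\varphi\equiv1+\xi_V\bmod\hbar^2$.*

(b) *Modulo $\hbar$, $F(a)=a$ and $J=\mathrm{id}$.*

(c) *The reduction of $F$ modulo $\hbar^2$ extends to $\mathcal C_2$, with $F(\hbar\psi)=\hbar\psi$ and $F(\sigma)=J\tau J^{-1}$. Here $\tau$ is the left $\mathcal O_\hbar$-linear map with $\tau(v\otimes w)=w\otimes v$ for $v\in V$, $w\in W$.*

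(d) *If $\pi=0$, then $\star$ is the ordinary product and $F$ is the identity on $\operatorname{End}(\mathbf 1)=\mathcal O[[\hbar]]$.*

*Proof.* **Step 1: twisting.** A Maurer–Cartan element $p\in\hbar Y^2[[\hbar]]$ of the dg Lie algebra of letters gives a new bialgebra differential $d+[p,\cdot]$. A gauge equivalence by $\gamma\in\hbar Y^1[[\hbar]]$ gives an isomorphism $\exp[\gamma,\cdot]$ of the twisted bialgebras. By Lemma 1(c), twisting $K(T)$ by $\hbar\pi$ gives the bialgebra that defines $\mathcal C(T_\pi)$.

Quasi-isomorphisms of dg Lie algebras induce bijections on gauge classes of such Maurer–Cartan elements. This is the Goldman–Millson theorem; see [Y] for the complete version. So we can transport $\hbar\pi$ along Proposition 2. We obtain a zigzag of twisted bialgebras that reduces to the original one modulo $\hbar$. It ends with $K_D$ twisted by some $\Pi\in\hbar D^2[[\hbar]]$, and $\star=\mu+\Pi$ is a star product. If $\pi=0$, we take all these Maurer–Cartan elements to be zero.

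**Step 2: bimodules.** Over the twisted $K_D$, put $\varphi_V=1+\xi_V$. The brace formulas turn the conditions $dg_V=0$ and $\partial a=0$, for $a$ of degree zero, into
$$\varphi_V(f\star f')=\varphi_V(f)\star\varphi_V(f'),\qquad a\star\varphi_W(f)=\varphi_V(f)\star a.$$
Thus an object is a bimodule that is free as a left module, and a morphism is a bimodule map. Composition is matrix multiplication. The brace formulas also give
$$(\varphi_{V\otimes W})_{ac,bd}=(\varphi_V)_{ab}\circ(\varphi_W)_{cd},\qquad a\otimes W=a\otimes1,\qquad V\otimes a=\varphi_V(a).$$
These are the formulas for the tensor product of bimodules. We get a monoidal functor to bimodules that sends $\sigma$ to $\tau$.

**Step 3: transport.** Identify every $\bar H$ in the zigzag with $T$. Each functor $f_*$ in the zigzag preserves the following data:

- underlying vector spaces;
- the class of $\xi/\hbar$ modulo $\hbar$;
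- reductions of morphisms modulo $\hbar$;
- the morphisms $\hbar\psi$ and $\sigma$.

For an arrow pointing backwards, Lemma 3 gives objects $GV$ and special isomorphisms $e_V:f_*GV\to V$. We take $G\mathbf 1=\mathbf 1$ and $e_{\mathbf 1}=1$. These choices define a monoidal quasi-inverse $G$, on both $\mathcal C$ and $\mathcal C_2$, by
$$f_*G(a)=e_W^{-1}\circ a\circ e_V,\qquad f_*J=e_{V\otimes W}^{-1}\circ(e_V\otimes e_W).$$
Then $J$ is special, and $G$ preserves underlying spaces, reductions of morphisms, and the morphisms $\hbar\psi$.

For the remaining data, let $e=e_0+\hbar e_1+\cdots:(V,\xi)\to(V,\xi')$ be special, and use subscripts for coefficients of powers of $\hbar$. Since $1\in T$ is central for the bracket, the bracket of an entry of $e_0$ with any cocycle is exact.

The coefficient of $\hbar$ in $\partial e=0$ is
$$b_1e_1+[p_1,e_0]+b_2(\xi_1|e_0)+b_2(e_0|\xi'_1)=0,$$
where $b_1,b_2$ are untwisted. Thus $\xi_1$ and $\xi'_1$ are cohomologous.

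Next, identify $V\otimes W$ with $W\otimes V$. Then
$$e\otimes W-W\otimes e\equiv\hbar[e_0,(\xi_W)_1]\pmod{\hbar^2},$$
which is exact. So $\sigma$ is natural with respect to special morphisms, and therefore $G(\sigma)\circ J=J\circ\sigma$.

Let $F$ be the composite of these functors with the functor of Step 2. Properties (a)–(d) follow, since $D^0$ and $D^1$ contain no nonzero coboundaries. ∎

## 5. Proof of Theorem A

### Step 1. A Gerstenhaber algebra attached to $r$

The Lie–Rinehart algebra $\widetilde L=\Theta\oplus(\mathcal O\otimes\mathcal A)$ acts on $N_0=\mathcal O\otimes\mathcal A$ by differentiation and left multiplication. It acts on $\mathcal O$ through its anchor, the projection to $\Theta$. Thus it acts by derivations on the square-zero extension $\mathcal O'=\mathcal O\oplus N_0$. Write $x\cdot z$ for the Lie derivative on tensor powers of $\widetilde L$ over $\mathcal O$.

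Write $r$ as a sum of pure tensors, and set
$$\mathbf r=r+\sum_i(h_i\otimes\partial_i-\partial_i\otimes h_i)=\sum_\alpha x_\alpha\otimes y_\alpha,\qquad t=\mathbf r+\mathbf r^{21}=r+r^{21}.$$
Using this sum, expand $[\mathbf r^{12},\mathbf r^{13}]+[\mathbf r^{12},\mathbf r^{23}]+[\mathbf r^{13},\mathbf r^{23}]$ and project to the third tensor power over $\mathcal O$. The terms with $\partial_i$ as a tensor factor cancel, because $r$ has weight zero. The other terms give the left side of (1). So the expression vanishes. We write this in two ways:
$$\begin{aligned}\sum(x_\alpha\cdot\mathbf r)\otimes y_\alpha&=\sum x_\alpha\otimes x_\beta\otimes[y_\alpha,y_\beta],\\ \sum x_\alpha\otimes(y_\alpha\cdot\mathbf r)&=-\sum[x_\alpha,x_\beta]\otimes y_\alpha\otimes y_\beta.\end{aligned}\tag{6}$$
Symmetrize the first equation in factors $1,2$ and the second in factors $2,3$. We get
$$\sum(x_\alpha\cdot t)\otimes y_\alpha=0,\qquad\sum x_\alpha\otimes(y_\alpha\cdot t)=0.\tag{7}$$

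The map $x\mapsto x\cdot t$ is $\mathcal O$-linear, since both factors of $t$ have zero anchor. In case 1, let $L$ be its kernel. Since $\mathcal O$ is a field, (7) gives $\mathbf r\in L\otimes_{\mathcal O}L$. In case 2, let $L=\Theta\oplus(\mathcal O\otimes\mathfrak g)$. In both cases $L$ is a Lie–Rinehart subalgebra and a free direct summand of $\widetilde L$, with
$$L\cdot t=0,\qquad\mathbf r\in L\otimes_{\mathcal O}L.$$

Consider the Gerstenhaber algebras of the Lie–Rinehart algebras $L$ and $\mathcal O'\otimes_{\mathcal O}L$:
$$E=\Lambda_{\mathcal O}L,\qquad E'=\mathcal O'\otimes_{\mathcal O}E=E\oplus N,\qquad N=E\otimes\mathcal A.$$
Products and brackets of two elements of $N$ vanish. With the convention $x\wedge y=x\otimes y-y\otimes x$, put
$$d_{E'}=[\mathbf r-t/2,\,\cdot\,]+\tfrac12d_t.$$
Here $d_t$ is the derivation that vanishes on $E$ and sends $v\in N_0$ to $\sum t'\,t''(v)$, where $t=\sum t'\otimes t''$.

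The map $d_t$ is also a derivation of the bracket. It is enough to check this on pairs of generators. For $L\times N_0$ it is the identity $L\cdot t=0$. For $\mathcal O\times N_0$ it holds because $t'$ has zero anchor. The other pairs are trivial. So $d_{E'}$ is a derivation of both operations.

To prove $d_{E'}^2=0$, note that the same formula defines a derivation of the product on $\mathcal O'\otimes_{\mathcal O}\Lambda\widetilde L$. For $a\in\mathcal O'$ and $x\in\widetilde L$ it is given by
$$d_{E'}a=\sum x_\alpha\,y_\alpha(a),\qquad d_{E'}x=-x\cdot\mathbf r+\tfrac12x\cdot t.$$
Hence
$$d_{E'}^2a=\sum\big(-x_\alpha\cdot\mathbf r+\tfrac12x_\alpha\cdot t\big)\,y_\alpha(a)+\sum(x_\alpha\otimes x_\beta)\,[y_\alpha,y_\beta](a)=0,$$
by (6) and (7). For $x\in L$ it follows that $[d_{E'}^2x,a]=0$ for all $a\in\mathcal O'$. Evaluation at $\lambda_1,\dots,\lambda_n$ and at $1\in N_0$ identifies $\widetilde L$ with $\mathcal O^n\oplus N_0$. So all contractions of the trivector $d_{E'}^2x$ vanish, and $d_{E'}^2x=0$.

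Thus $E\subset E'$ are dg Gerstenhaber algebras, and $d_E\lambda_i=h_i$. The anchor sends $\mathbf r-t/2$ to zero, so it defines a morphism $E\to T_0$, where $T_0$ is $T$ with $\pi=0$.

### Step 2. An object with a universal property

For objects $Z,W$ of $\mathcal C(E)$, the splitting $E'=E\oplus N$ gives
$$\mathcal C(E')(Z,W)=\mathcal C(E)(Z,W)\oplus\mathcal N(Z,W),$$
where $\mathcal N$ consists of the morphisms with entries in $N$.

Let $V=\mathcal A$, and let $u\in\operatorname{Hom}(V,N_0)$ be the column matrix $u(v)=1\otimes v$. Matrix multiplication $a\mapsto au$ is the tautological identification of $\operatorname{Hom}(V,E\otimes V)$ with $\operatorname{Hom}(V,N)$. The equation $\mathrm{pr}\,d(g|u)=0$ reads
$$\xi u=\hbar\,d_{E'}u+\sum_{m\ge2}b_{m+1}(\xi|\cdots|\xi|u).\tag{8}$$
By recursion on powers of $\hbar$, it has a unique solution $\xi\in\hbar\operatorname{Hom}(V,E^1\otimes V)[[\hbar]]$. Writing $r=\sum r'\otimes r''$ with $r''\in\mathcal A$, we have
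$$\xi(v)=\hbar\Big(\sum r'\otimes r''v-\sum_i\partial_i\otimes h_iv\Big)+O(\hbar^2).\tag{9}$$

Put $c=\mathrm{pr}\,dg$. By (3) and (8), $d(g|u)=g|c|g|u$. Hence $\mathrm{pr}\,d(g|c|g|u)=0$. As a linear function of $c$, this expression is $cu$ modulo $\hbar$, so it is injective. Thus $c=0$. Therefore $(V,\xi)$ is an object of $\mathcal C(E)$, and $u\in\mathcal N(V,\mathbf 1)$.

For all objects $Z,W$, the map
$$\mathcal C(E)(Z,W\otimes V)\longrightarrow\mathcal N(Z,W),\qquad a\longmapsto(W\otimes u)\circ a\tag{10}$$
is bijective. Indeed, it comes from a map of complexes that modulo $\hbar$ is the tautological identification, up to sign.

Right multiplication $m_a$ by $a\in\mathcal A$ acts on $V$ and on $N$, and $\mathrm{id}_E\oplus m_a$ is an endomorphism of the dg Gerstenhaber algebra $E'$. The recursion (8) shows that $\xi$ commutes with $m_a$. So $m_a$ is a constant endomorphism of the object $V$.

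### Step 3. The anchor of $\xi$ has no quantum corrections

We claim that the image $\bar\xi$ of $\xi$ in $T_0$ is exactly
$$\bar\xi(v)=-\hbar\sum_i\partial_i\otimes h_iv.\tag{11}$$

Let $\iota=\operatorname{ad}_{\lambda_i}$, acting letterwise. By Lemma 1(c), $d\iota+\iota d=\hbar\operatorname{ad}_{h_i}$. Apply this identity to the closed matrix $g|u$. Since $\iota u=0$ for degree reasons, we get
$$u\circ(\iota\xi)=\mathrm{pr}\,d(g|\iota\xi|g|u)=\hbar[h_i,u].$$
The right side is the map $v\mapsto\hbar h_iv$. It equals $u\circ\hbar\ell_i$, where $\ell_i$ is the constant matrix of left multiplication by $h_i$. Composition with $u$ is injective on cochains, so $[\lambda_i,\xi]=\hbar\ell_i$. As $[\lambda_i,X]=-X(\lambda_i)$ for $X\in L$, this proves (11).

### Step 4. The braiding

Use (10) to define $c_W:V\otimes W\to W\otimes V$ in $\mathcal C(E)$ by
$$(W\otimes u)\circ c_W=u\otimes W.\tag{12}$$
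For a morphism $a:W\to W'$ we have
$$(a\otimes V)\circ c_W=c_{W'}\circ(V\otimes a),\qquad c_{W\otimes W'}=(W\otimes c_{W'})\circ(c_W\otimes W').$$
Indeed, (10) sends both sides of the first equation to $u\otimes a$, and both sides of the second to $u\otimes W\otimes W'$. Take $a=c_V$ in the first equation and use the second. This gives the braid relation
$$(c_V\otimes V)(V\otimes c_V)(c_V\otimes V)=(V\otimes c_V)(c_V\otimes V)(V\otimes c_V).\tag{13}$$

The endomorphism $\mathrm{id}_E\oplus m_a$ induces a strict monoidal functor that fixes $\mathcal C(E)$ and sends $u$ to $u\circ m_a$. Applying it to (12) and using (10) gives $c_W\circ(m_a\otimes W)=(W\otimes m_a)\circ c_W$. Together with naturality in $W$, this yields
$$c_V\circ(m_a\otimes m_b)=(m_b\otimes m_a)\circ c_V.\tag{14}$$

Finally we compute $c_V$ modulo $\hbar^2$. In a basis of $V$, the difference $u\otimes V-(V\otimes u)\circ\sigma$ is, to this order,
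$$v_a\otimes v_c\longmapsto\sum_d[u(v_a),\xi_{cd}]\otimes v_d=-\hbar\sum r'v_a\otimes r''v_c.$$
Here we used (9) and $\partial_i(1\otimes v_a)=0$. Therefore
$$c_V\equiv\sigma\circ(1-\hbar r)\pmod{\hbar^2},\tag{15}$$
where $r$ acts by left multiplication.

### Step 5. The dynamical R-matrix

Pass to $\mathcal C(T_0)$ and apply Proposition 5 with $\pi=0$. The maps $F(m_a)$ give $F(V)$ a right $\mathcal A$-action by bimodule endomorphisms.

Let $V_0\subset\mathcal A$ be the unital subalgebra generated by the $h_i$. By (11), $V_0$ defines an object of $\mathcal C(T_0)$, and both the inclusion $j:V_0\to V$ and $\ell_i:V\to V$ are constant morphisms. They satisfy $\ell_i\circ j=m_{h_i}\circ j$. Put $z=F(j)(1)$. Then $F(\ell_i)z=F(m_{h_i})z$.

The map
$$(\mathcal O\otimes\mathcal A)[[\hbar]]\longrightarrow F(V),\qquad f\otimes a\longmapsto f\cdot F(m_a)z$$
is the identity modulo $\hbar$. We use it as new coordinates on $F(V)$. In these coordinates $F(m_a)$ is right multiplication by $a$, and $F(\ell_i)$ is left multiplication by $h_i$.

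Regard $\lambda_i$ as an endomorphism of $\mathbf 1$ in $\mathcal C(T_0)$. Lemma 1(c) and (11) give
$$V\otimes\lambda_i-\lambda_i\otimes V=-[\lambda_i,\bar\xi]=-\hbar\ell_i.$$
By Proposition 5(d), the right action of $\lambda_i$ on $F(V)$ is therefore left multiplication by $\lambda_i-\hbar h_i$. Hence
$$v\cdot f=f(\lambda-\hbar h)\,v\tag{16}$$
for every polynomial $f$ in the $\lambda_i$. In each order in $\hbar$, both sides are differential operators in $f$. Such operators are determined by their values on polynomials, so (16) holds for all $f\in\mathcal O$.

Identify the $m$-th bimodule tensor power of $F(V)$ with $(\mathcal O\otimes\mathcal A^{\otimes m})[[\hbar]]$ by moving functions to the left, and put $\check R=J^{-1}F(c_V)J$. This map is left $\mathcal O[[\hbar]]$-linear. By (14) it has the form $\check R=\tau R$, where $\tau$ is the flip and $R$ is left multiplication by an element of $(\mathcal O\otimes\mathcal A\otimes\mathcal A)[[\hbar]]$. We check the three required properties.

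*Weight zero.* The map $\check R$ commutes with the right action of $\lambda_i$, which is left multiplication by $\lambda_i-\hbar h_i^{(1)}-\hbar h_i^{(2)}$.

*Classical limit.* Our change of coordinates has the form $1+\hbar\theta$ modulo $\hbar^2$. On the tensor square it is $1+\hbar(\theta\otimes1+1\otimes\theta)$, which commutes with the flip. So (15) and Proposition 5(c) give $R\equiv1-\hbar r\bmod\hbar^2$.

*The equation.* By (16), the braid relation (13) becomes
$$\check R^{12}(\lambda)\,\check R^{23}(\lambda-\hbar h^{(1)})\,\check R^{12}(\lambda)=\check R^{23}(\lambda-\hbar h^{(1)})\,\check R^{12}(\lambda)\,\check R^{23}(\lambda-\hbar h^{(1)}).$$
Moving the flips to the left and cancelling them gives (2). ∎

## 6. Proof of Theorem B

Let $\mathcal O=C^\infty(M)$. We may assume that $A$ has positive rank. Let $E=\Gamma(\Lambda A^*)$, with the differential $d_A$ and the Schouten bracket of $A^*$. Let $\rho_*$ be the anchor of $A^*$.

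The formula $[\pi,f]=\rho_*(d_Af)$ defines a Poisson bivector on $M$ [MX, KS]. The Gerstenhaber morphism $\rho_*:E\to T_\pi$ commutes with the differentials on functions. It then does so on $\Gamma(A^*)$, because both differentials are derivations of the bracket and a bivector is determined by its brackets with functions. So $\rho_*$ is a dg morphism. Composing with Proposition 5 gives a monoidal functor, again written $(F,J)$, from $\mathcal C(E)$ to $\mathcal O_\hbar$-bimodules.

By (5), an object $(W,\hbar\omega+\cdots)$ defines a flat $A$-connection on $\overline W=\mathcal O\otimes W$. Thus $\overline W$ is a $U$-module. Also by (5), the complex $(\operatorname{Hom}^\bullet(V,W),\partial/\hbar)$ reduces modulo $\hbar$ to the Lie algebroid complex
$$\big(C^\bullet(A;\operatorname{Hom}_{\mathcal O}(\overline V,\overline W)),\nabla\big).$$
This complex computes $\operatorname{Ext}_U(\overline V,\overline W)$, as one sees by tensoring Rinehart's resolution $U\otimes_{\mathcal O}\Gamma(\Lambda^\bullet A)$ of $\mathcal O$ [R] with the $\mathcal O$-free module $\overline V$. In particular, if $\overline V=U$, its cohomology is $\overline W$, concentrated in degree zero.

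### Step 1. The functor is representable

First, $U$ is a free left $\mathcal O$-module with a basis containing $1$. Indeed, the Poincaré–Birkhoff–Witt theorem [R] gives
$$U\cong\mathcal O\cdot1\oplus\bigoplus_{m\ge1}\Gamma(S^mA).$$
Group the summands with $m\ge1$ into finite blocks of rank greater than $\dim M$. Each block has a nowhere vanishing section. Their sum is therefore the direct sum of a countably generated projective module and a free module of countably infinite rank. Such a module is free, by Eilenberg's swindle.

Write $U=\mathcal O\otimes P$, where $P$ has a basis $(v_b)$ with $v_0=1$. Let $\omega$ be the connection matrix of the left regular module $U$.

We lift $\omega$ to an object. For $\xi=\hbar\omega$, the matrix $c=\mathrm{pr}\,dg$ is divisible by $\hbar^3$. Suppose that $c=\hbar^{m+1}c_0$ with $m\ge2$. The identity $\mathrm{pr}\,d(g|c|g)=0$ gives $\nabla c_0\equiv0\bmod\hbar$. Adding $\hbar^my$ to $\xi$ changes $c$ by $\hbar^{m+1}\nabla y$ modulo $\hbar^{m+2}$. Since $\operatorname{Ext}^2_U(U,U)=0$, we can remove the leading term of $c$. Iterating, we obtain an object $(P,\xi)$ with $\overline P=U$.

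For every object $W$ we have $\operatorname{Ext}^1_U(U,\overline W)=0$. Correcting order by order gives the following lifting property.

> (L) If $a\in\operatorname{Hom}^0(P,W)$ and $\partial a\equiv0\bmod\hbar^{m+1}$, where $m\geq 1$, then $a$ is congruent modulo $\hbar^m$ to a morphism.

Thus $\mathcal C(E)(P,W)$ is complete and torsion-free, with reduction $\operatorname{Hom}_U(U,\overline W)=\overline W$. The natural map
$$\mathcal C(E)(P,W)\longrightarrow F(W),\qquad a\longmapsto F(a)(v_0)\tag{17}$$
is an isomorphism modulo $\hbar$, by Proposition 5(b). Hence it is an isomorphism.

### Step 2. The bialgebroid

Let $U_\hbar$ be the algebra of natural endomorphisms of $F$, viewed as a functor to $\mathbb R[[\hbar]]$-modules. By (17) and Yoneda's lemma, $x\mapsto xv_0$ identifies $U_\hbar$ with $F(P)=U[[\hbar]]$. Its unit is $1$. Modulo $\hbar$, its action on $F(W)$ is the action of $U$ on $\overline W$. In particular, its product deforms that of $U$.

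For $f\in\mathcal O_\hbar$, $w\in F(W)$ and $x\in U_\hbar$, define
$$\alpha(f)w=f\cdot w,\qquad\beta(f)w=w\cdot f,$$
$$\Delta(x)=J^{-1}\big(xJ(v_0\otimes v_0)\big),\qquad\varepsilon(x)=x1\in F(\mathbf 1).$$
Then $\alpha$ is a homomorphism, $\beta$ is an antihomomorphism, and their images commute. The bimodule structure of $F(P)$ is $f\cdot x\cdot f'=\alpha(f)\beta(f')x$. For this structure, $\Delta:U_\hbar\to U_\hbar\otimes_{\mathcal O_\hbar}U_\hbar$ and $\varepsilon:U_\hbar\to\mathcal O_\hbar$ are bimodule maps, and they preserve $1$.

By (17) and naturality,
$$xJ(v\otimes w)=J\big(\Delta(x)(v\otimes w)\big)\qquad\text{for all }v\in F(V),\ w\in F(W).\tag{18}$$
The remaining bialgebroid axioms follow from (18).

- Applying it to $v_0\cdot f\otimes v_0=v_0\otimes f\cdot v_0$ gives $\Delta(x)(\beta(f)\otimes1-1\otimes\alpha(f))=0$.
- Applying it to $\Delta(y)$ gives $\Delta(xy)=\Delta(x)\Delta(y)$.
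- By associativity of $J$, both iterated coproducts of $x$ describe its action on $v_0\otimes v_0\otimes v_0$. So $\Delta$ is coassociative.
- Taking $V=\mathbf 1$ or $W=\mathbf 1$ gives the counit identities.

Also $\ker\varepsilon$ is a left ideal, since it is the annihilator of $1\in F(\mathbf 1)$. Modulo $\hbar$, $J$ is the identity and tensor products carry the tensor product connection. So all these maps reduce to the usual ones on $U$, and $U_\hbar$ is a quantum groupoid.

### Step 3. The classical limit

Put $\omega_b=\omega_{0b}\in\Gamma(A^*)$. Every $X\in\Gamma(A)\subset U$ satisfies
$$X=\nabla_Xv_0=\sum_bX_bv_b,\qquad X_b=\langle\omega_b,X\rangle.\tag{19}$$
By Proposition 5(a),
$$v_0\cdot f\equiv fv_0+\hbar\sum_b\rho_*(\omega_b)(f)\,v_b=fv_0+\hbar\,d_*f\pmod{\hbar^2}.\tag{20}$$
Therefore $\delta f=-d_*f$.

To find $\delta X$, we compute $\Delta X-\tau\Delta X$ modulo $\hbar^2$ in two ways.

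First, write $\Delta X\equiv X\otimes v_0+v_0\otimes X+\hbar\Delta^1X$, and move all functions to the left using (19) and (20). This gives
$$\Delta X-\tau\Delta X\equiv\hbar\,\delta X+\hbar\sum_{b,c}\big(\rho_*(\omega_b)X_c-\rho_*(\omega_c)X_b\big)\,v_b\otimes v_c.\tag{21}$$

Second, consider the constant flip matrix $\sigma\in\operatorname{Hom}^0(P\otimes P,P\otimes P)$. We have
$$\xi_{P\otimes P}=\xi\otimes1+1\otimes\xi+\mathrm{pr}(\xi*\xi)+O(\hbar^3).$$
The formula for $\partial$ on constant matrices, with Lemma 1(a), gives $\partial\sigma=\hbar^2\chi+O(\hbar^3)$, where
$$\chi(v_0\otimes v_0)=\sum_{b,c}[\omega_b,\omega_c]\otimes v_b\otimes v_c.$$

By (17), choose a morphism $a:P\to P\otimes P$ with $F(a)v_0=J(v_0\otimes v_0)$. The Leibniz rule gives $\partial(\sigma\circ a)\equiv\hbar^2\chi\circ a\bmod\hbar^3$. Thus $\chi\circ a$ is $\nabla$-closed modulo $\hbar$. Since $\operatorname{Ext}^1_U(U,-)=0$, it equals $\nabla\psi$ for some $\psi$.

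By (L), $\sigma\circ a-\hbar\psi$ is congruent to a morphism modulo $\hbar^2$. Its image under $F$ therefore commutes with $X\in U_\hbar$ modulo $\hbar^2$. By Proposition 5(c), this image is $J\tau J^{-1}F(a)-\hbar\psi$. Since $F(a)$ also commutes with $X$, we obtain
$$[X,J\tau J^{-1}]\,F(a)\equiv\hbar\nabla_X\psi=\hbar\,\langle\chi,X\rangle\circ a\pmod{\hbar^2}.$$
Evaluating at $v_0$ gives
$$\Delta X-\tau\Delta X\equiv\hbar\sum_{b,c}\langle[\omega_b,\omega_c],X\rangle\,v_b\otimes v_c.\tag{22}$$

Comparing (21) and (22), and using (19), we find
$$\begin{aligned}\delta X&=-\sum_{b,c}\Big(\rho_*(\omega_b)X_c-\rho_*(\omega_c)X_b-\langle[\omega_b,\omega_c],X\rangle\Big)v_b\otimes v_c\\&=-\sum_{b,c}(d_*X)(\omega_b,\omega_c)\,v_b\otimes v_c=-d_*X.\end{aligned}$$
So $\delta=-d_*$ on functions and on sections. Replacing $\hbar$ by $-\hbar$ gives a quantization of $(A,A^*)$. ∎
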